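# Dimension-free maximal inequalities for all convex bodies and all p > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hardy–Littlewood maximal operator of an arbitrary symmetric convex body in $\mathbb R^n$ is bounded on $L^p$ for every $p>1$, with a constant depending only on $p$. Bourgain and Carbery proved this in 1986 for $p>3/2$. Our theorem holds for every log-concave probability measure with barycenter at the origin. We also extend the dimension-free variational and jump inequalities from $3/2<p<4$ to $1<p<\infty$. The main step is a Hellinger-type inequality for dilations of a log-concave measure. We prove it by running the heat flow with the Hessian of the moment map as its covariance.

## 1. Introduction

For a symmetric convex body $K\subset\mathbb R^n$ let
$$M_Kf(x)=\sup_{t>0}\frac1{|K|}\int_K|f(x+ty)|\,dy .$$

### Previous results

Stein [S2, SS] proved that for the Euclidean ball, $\|M_K\|_{p\to p}$ is bounded independently of $n$ for every $p>1$. Bourgain [B1] proved a bound independent of $n$ and $K$ for $p=2$. Bourgain [B2] and Carbery [Ca] extended it to $p>3/2$, and to all $p>1$ if $t$ is restricted to powers of $2$.

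For the full maximal operator and $1<p\le3/2$, dimension-free bounds were known only for special bodies. The main examples are the $\ell^q$ balls with $q<\infty$ (Müller [Mü]) and the cube (Bourgain [B3]). Criado and Soria [CS] treated Euclidean balls for a class of radial measures. The conjecture that a bound depending only on $p$ holds for all $K$ and all $p>1$ has remained open; see the surveys [DGM, BMSW2]. Variational and jump inequalities for general symmetric $K$ were known for $3/2<p<4$ [BMSW1, MSZ2].

### New results

Let $\mu$ be a probability measure on $\mathbb R^n$ with a log-concave density and barycenter $0$. Put
$$A_tf(x)=\int f(x+ty)\,d\mu(y),\qquad t\ge0 .$$
Let $P_t$ be the same operator for the centered Gaussian measure with the same covariance as $\mu$. Throughout, $C$ and $c$ denote positive absolute constants, and subscripts indicate any dependence on parameters.

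**Theorem 1.** *For every $n$, every such $\mu$, and $1<p<\infty$,*
$$\Big\|\sup_{t>0}|A_tf|\Big\|_p\le C\Big(\frac p{p-1}\Big)^7\|f\|_p .$$
*In particular, this bounds $M_K$ for every convex body with barycenter $0$, and so for every symmetric convex body.*

There is no weak type $(1,1)$ analogue, by Aldaz's theorem on cubes [A]. We have not optimized the exponent $7$.

For a function $\phi$ on $(0,\infty)$, let $V_r(\phi)$ be the supremum of $(\sum_i|\phi(t_{i+1})-\phi(t_i)|^r)^{1/r}$ over finite increasing sequences. Let $N_\lambda(\phi)$ be the supremum of the numbers $N$ for which there are $s_1<t_1\le\dots\le s_N<t_N$ with $|\phi(t_i)-\phi(s_i)|>\lambda$ for all $i$.

**Theorem 2.** *For $1<p<\infty$,*
$$\|V_2(A_tf-P_tf)\|_p\le C_p\|f\|_p .$$
*Consequently, for all $\lambda>0$ and $r>2$,*
$$\|\lambda N_\lambda(A_tf)^{1/2}\|_p\le C_p\|f\|_p,\qquad \|V_r(A_tf)\|_p\le C_{p,r}\|f\|_p .$$

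Both theorems follow from a nonlinear estimate.

**Theorem 3.** *Let $1<p<2$ and $0\le f\in L^p(\mathbb R^n)$. For $0<t\le t'\le2t$,*
$$\big\|(A_{t'}f)^{p/2}-(A_tf)^{p/2}\big\|_2^2\le\frac{C}{(p-1)^2}\,\frac{t'-t}{t}\,\big(\|f\|_p^p-\|P_tf\|_p^p\big).\tag{1}$$
*Also,*
$$\big\|(A_tP_tf)^{p/2}-(P_tf)^{p/2}\big\|_2^2\le\frac{2}{p-1}\big(\|f\|_p^p-\|P_tf\|_p^p\big).\tag{2}$$

Inequality (2) is elementary, and the main point is (1). It says that $t\mapsto(A_tf)^{p/2}$ is $\frac12$-Hölder with values in $L^2$. By chaining, the maximal function over $2^k$ equally spaced dilations in $[1,2]$ then has $L^p$ norm polynomial in $k$. Interpolation with the exponential gain available on $L^2$ removes this loss.

To prove (1), we write a random vector with law $\mu$ as $Y=\nabla\psi(W)$, where $W$ has density $e^{-\psi}$, and put $\tau=\nabla^2\psi(W)$. With $G$ an independent standard Gaussian vector, we study
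$$u(s,t,x)=\mathbb E\,f\big(x+tY+(s\tau)^{1/2}G\big).$$
The Monge–Ampère equation for $\psi$ will show that the $s$- and $t$-derivatives of $u^{p/2}$ are $O(s^{-1/2})$ in $L^2$.

The geometry of $\psi$ used here is due to Klartag [K], building on work of Kolesnikov. Fathi [F] observed that $\tau$ is a Stein kernel. Its recent use in the thin-shell and KLS problems [ChK, L] suggested trying it here, although we need no result on those problems. The dyadic decomposition in Sections 5 and 6 is of the kind used in [BMSW1, MSZ2].

### Normalization and standard facts

All the statements are invariant under linear changes of variables. We therefore assume that $\mu$ is *isotropic*, meaning centered with covariance $I$. Then $P_tf(x)=\mathbb Ef(x+tG)$ and $P_sP_t=P_{\sqrt{s^2+t^2}}$.

Put $\Delta_i=P_{2^i}-P_{2^{i+1}}$. For $1<p<\infty$ and $r>2$, the theory of symmetric diffusion semigroups gives
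$$\Big\|\sup_t|P_tf|\Big\|_p\le \frac p{p-1}\|f\|_p,\qquad \Big\|\Big(\sum_{i\in\mathbb Z}|\Delta_if|^2\Big)^{1/2}\Big\|_p\le C_p\|f\|_p,\tag{3}$$
$$\|\lambda N_\lambda(P_tf)^{1/2}\|_p\le C_p\|f\|_p,\qquad\|V_r(P_tf)\|_p\le C_{p,r}\|f\|_p.\tag{4}$$
See [S1, DGM] for (3), and [MSZ1, JR] for (4). Theorem 1 uses only the first inequality in (3).

## 2. The heat flow with matrix time

In Sections 2–4, fix $1<p<2$. The function
$$Q(u,v)=u^{p-2}v^2\qquad(u>0,\ v\in\mathbb R)$$
is jointly convex. Indeed, $Q_{vv}>0$, and the Hessian determinant is $2(2-p)(p-1)u^{2p-6}v^2\ge0$.

Until Step 4 of Section 4, $f$ is a smooth, strictly positive function on a torus $\mathbb R^n/N\mathbb Z^n$. Integrals in $x$ are over this torus, with Lebesgue measure. For a positive semidefinite matrix $\Sigma$ define
$$U_\Sigma(x)=\mathbb Ef(x+\Sigma^{1/2}G),$$
$$H(\Sigma)=\frac2{p(p-1)}\int(f^p-U_\Sigma^p)\,dx,\qquad J(\Sigma)=\int U_\Sigma^{p-2}\,\nabla U_\Sigma\otimes\nabla U_\Sigma\,dx .$$

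We write $d(\cdot)[B]$ for the derivative in $\Sigma$ in the direction of a symmetric matrix $B$. The Fourier series of $U=U_\Sigma$ shows that
$$dU[B]=\tfrac12\operatorname{tr}(B\nabla^2U),$$
and that every derivative of $U$ in $(\Sigma,x)$ is bounded and continuous on the closed cone $\Sigma\ge0$. Since $U\ge\min f>0$, the same holds for the derivatives of $H$ and $J$.

Put $\kappa=(2-p)(p-1)/2$, and define the symmetric matrices
$$X_1=U^{p/2-1}\Big(\nabla^2U-(2-p)\frac{\nabla U\otimes\nabla U}{U}\Big),\qquad X_2=\sqrt\kappa\,U^{p/2-2}\,\nabla U\otimes\nabla U .$$
Part (a) of the next lemma is a matrix form of the usual de Bruijn and Bakry–Émery computations.

**Lemma 4.** *Let $B$ be symmetric and $\Theta$ positive definite.*

*(a) We have $dH[B]=\operatorname{tr}(BJ)$ and $dJ[B]=-\sum_{i=1}^2\int X_iBX_i\,dx$.*

*(b) We have $d^2H[B,B]\ge\operatorname{tr}\big(B\Theta^{-1}B\;dJ[\Theta]\big)$.*

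*(c) We have $\operatorname{tr}(\Sigma J(\Sigma))\le H(\Sigma)\le H(I)+\operatorname{tr}(\Sigma J(I))$.*

*Proof.* (a) The first formula is one integration by parts. For the second, fix $e\in\mathbb R^n$ and put $v=e\cdot\nabla U$. Then $e\cdot Je=\int Q(U,v)\,dx$, and $v$ satisfies the same heat equation as $U$. Writing $B(a,b)=a\cdot Bb$ and integrating by parts,
$$e\cdot dJ[B]e=-\int U^{p-2}\Big[B(\nabla v,\nabla v)-2(2-p)\frac vU B(\nabla U,\nabla v)+\frac{(2-p)(3-p)}2\frac{v^2}{U^2}B(\nabla U,\nabla U)\Big]dx .$$
Since $(2-p)(3-p)/2=(2-p)^2+\kappa$, the integrand equals $\sum_iB(X_ie,X_ie)$.

(b) Let $X$ be symmetric. Applying $\operatorname{tr}(Z^2)\le\operatorname{tr}(ZZ^T)$ to $Z=\Theta^{-1/2}BX\Theta^{1/2}$ gives
$$\operatorname{tr}(BXBX)\le\operatorname{tr}(B\Theta^{-1}B\,X\Theta X).\tag{5}$$
By (a), $d^2H[B,B]=-\sum_i\int\operatorname{tr}(BX_iBX_i)\,dx$. Now (b) follows from (5) and (a).

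(c) By (a), $H$ is nondecreasing and concave along every positive semidefinite direction. Since $H(0)=0$, this gives the first inequality. It also gives $H(\Sigma)\le H(I+\Sigma)\le H(I)+dH(I)[\Sigma]$. ∎

**Lemma 5.** *Let $\Theta>0$, $s>0$ and $U=U_{s\Theta}$. Let $B$ be a symmetric matrix and $T$ a symmetric $3$-tensor. Write $T(v)=(\sum_kT_{ijk}v_k)_{ij}$, and define the symmetric matrix $\Omega$ by*
$$v\cdot\Omega v=\|\Theta^{-1/2}T(v)\Theta^{-1/2}\|_{HS}^2 .$$
*Then*
$$\int U^{p-2}\big(\operatorname{tr}B\nabla^2U\big)^2dx\le\frac2s\operatorname{tr}\big(B\Theta^{-1}B\,J(s\Theta/2)\big),\tag{6}$$
$$\int U^{p-2}\Big(\sum_{i,j,k}T_{ijk}\partial_{ijk}U\Big)^2dx\le\frac8{s^2}\operatorname{tr}\big(\Omega\,J(s\Theta/2)\big).\tag{7}$$

*Proof.* Put $\sigma=(s\Theta/2)^{1/2}$ and $\tilde U=U_{s\Theta/2}$, so that $U(x)=\mathbb E\tilde U(x+\sigma G)$. By Gaussian integration by parts, each of the two expressions being squared has the form $\mathbb E[\zeta\cdot\nabla\tilde U(x+\sigma G)]$. The random vector $\zeta$ is given respectively by
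$$\zeta=B\sigma^{-1}G\qquad\text{and}\qquad\zeta\cdot v=\operatorname{tr}\big((G\otimes G-I)\,\sigma^{-1}T(v)\sigma^{-1}\big).$$
By Jensen's inequality for $Q$ and translation invariance of $dx$, each left side is at most
$$\mathbb E\int Q(\tilde U,\zeta\cdot\nabla\tilde U)\,dx=\operatorname{tr}\big(\mathbb E[\zeta\otimes\zeta]\,J(s\Theta/2)\big).$$
In the first case, $\mathbb E[\zeta\otimes\zeta]=(2/s)B\Theta^{-1}B$. In the second case it equals $(8/s^2)\Omega$, because $\operatorname{Var}(G\cdot ZG)=2\|Z\|_{HS}^2$ for symmetric $Z$. ∎

## 3. The moment map

Call $\mu$ *regular* if its density is $e^{-V}\mathbf 1_K$, where $K$ is bounded, open and convex, and $V$ is smooth and convex on a neighborhood of $\overline K$. We use the following published result. Existence and smoothness are in [BB, CEK]. The Hessian bound is Theorem 1.1 of [K], whose introduction also states the other assertions.

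**Moment map theorem.** *Let $\mu$ be regular with barycenter $0$. There is a smooth convex $\psi:\mathbb R^n\to\mathbb R$ such that $d\nu=e^{-\psi(w)}dw$ is a probability measure and $\nabla\psi:\mathbb R^n\to K$ is a diffeomorphism pushing $\nu$ forward to $\mu$. It satisfies*
$$\log\det\nabla^2\psi=-\psi+V(\nabla\psi),\tag{8}$$
*and $\nabla^2\psi$ is positive definite and bounded on $\mathbb R^n$.*

The size of the bound on $\nabla^2\psi$ will not enter our estimates. Since $\psi$ is convex and $e^{-\psi}$ is integrable, $\psi\to\infty$ at infinity.

Let $\mu$ be regular and isotropic. Write $y=\nabla\psi(w)$, $\tau=\nabla^2\psi(w)=(\psi_{ij})$ and $\tau^{-1}=(\psi^{ij})$. Subscripts on $\psi$, $V$ and $F$ denote partial derivatives, and repeated indices are summed. Define
$$LF=\psi^{ij}F_{ij}-V_j(y)F_j .$$
Differentiating (8) gives
$$\psi^{ij}\psi_{ijk}=-\psi_k+V_j\psi_{jk}.\tag{9}$$
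It follows that $e^\psi\partial_i(e^{-\psi}\psi^{ij})=-V_j$. Therefore, for compactly supported $\chi\in C^1$,
$$\int\chi\,LF\,d\nu=-\int\nabla\chi\cdot\tau^{-1}\nabla F\,d\nu.\tag{10}$$

Let $e_1,\dots,e_n$ be the columns of $\tau^{-1/2}$, so that $\sum_\alpha e_\alpha\otimes e_\alpha=\tau^{-1}$. Let $B_\alpha=\partial_{e_\alpha}\tau$. By the symmetry of the tensor $\psi_{ijk}$,
$$\Omega:=\sum_\alpha B_\alpha\tau^{-1}B_\alpha\qquad\text{has entries}\qquad\Omega_{kl}=\psi^{ia}\psi^{jb}\psi_{ijk}\psi_{abl}.$$
This is the matrix $\Omega$ of Lemma 5 for $\Theta=\tau$ and $T=\nabla^3\psi$.

Differentiating (9) once more gives, entrywise, $L\tau=\Omega-\tau+\tau\,\nabla^2V(y)\,\tau$. Since $V$ is convex,
$$L\tau\ge\Omega-\tau\tag{11}$$
as symmetric matrices.

The next lemma justifies our integrations by parts in $w$.

**Lemma 6.** *(a) Suppose $F$ is smooth and bounded and $LF\ge g-h$, where $g,h$ are continuous, $g\ge0$, and $h$ is bounded. Then $\int g\,d\nu\le\int h\,d\nu$.*

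*(b) If $Z$ is a bounded smooth vector field with $\operatorname{div}Z\in L^1(\nu)$, then $\int\operatorname{div}Z\,d\nu=\int y\cdot Z\,d\nu$.*

*(c) We have $\int\tau\,d\nu=I$, $\operatorname{tr}\Omega\in L^1(\nu)$, and $\psi_{ijk}\in L^2(\nu)$.*

*Proof.* (a) Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\chi_R=\chi(\psi/R)$ has compact support, and
$$L\chi_R=R^{-1}\chi'(\psi/R)L\psi+R^{-2}\chi''(\psi/R)\,y\cdot\tau^{-1}y .$$
Here $L\psi=n-y\cdot\nabla V(y)$ is bounded. With $\eta(r)=\int_r^\infty|\chi''|$, formula (10) gives
$$R^{-1}\int|\chi''(\psi/R)|\,y\cdot\tau^{-1}y\,d\nu=\int\eta(\psi/R)L\psi\,d\nu=O(1).$$
Hence $\|L\chi_R\|_{L^1(\nu)}\to0$ as $R\to\infty$, and
$$\int\chi_R(g-h)\,d\nu\le\int\chi_RLF\,d\nu=\int F\,L\chi_R\,d\nu\longrightarrow0 .$$
Fatou's lemma gives (a).

(b) Integrate by parts against $\chi(|w|/R)$ and let $R\to\infty$.

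(c) By (b), $\int\tau\,d\nu=\int y\otimes y\,d\nu=I$. Applying (a) to $F=\operatorname{tr}\tau$ and using (11) gives $\operatorname{tr}\Omega\in L^1(\nu)$. Finally, $\sum\psi_{ijk}^2\le\|\tau\|_{op}^2\operatorname{tr}\Omega$. ∎

## 4. Proof of Theorem 3

By scaling, we may take $t=1$ in (1) and (2). In Steps 1–3, $\mu$ is regular and isotropic, and $f$ is as in Section 2.

Put $E=2H(I)$. Lemma 4(c) and $\int\tau\,d\nu=I$ give, for $0<s\le1$,
$$s\int\operatorname{tr}(\tau J(s\tau))\,d\nu\le\int H(s\tau)\,d\nu\le H(I)+s\operatorname{tr}J(I)\le E.\tag{12}$$
Define
$$a(s)=\int\operatorname{tr}(\Omega J(s\tau))\,d\nu,\qquad b(s)=\int y\cdot J(s\tau)y\,d\nu .$$
By Lemmas 4 and 6, these functions are finite, nonnegative, nonincreasing and $C^1$. With $X_i$ evaluated at $\Sigma=s\tau(w)$,
$$-a'(s)=\sum_i\iint\operatorname{tr}(\Omega X_i\tau X_i)\,dx\,d\nu,\qquad-b'(s)=\sum_i\iint|\tau^{1/2}X_iy|^2\,dx\,d\nu.\tag{13}$$

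### Step 1. For $0<s\le1$ we have $a(s)\le E/s$.

Use the chain rule, (11), and Lemma 4(b) with $\Theta=\tau$. With $J$, $dJ$ and $d^2H$ evaluated at $r\tau$, we get
$$\begin{aligned}
L\big[H(r\tau)\big]&=r\operatorname{tr}(J\,L\tau)+r^2\sum_\alpha d^2H[B_\alpha,B_\alpha]\\
&\ge r\operatorname{tr}(\Omega J)-r\operatorname{tr}(\tau J)+r^2\operatorname{tr}(\Omega\,dJ[\tau])\\
&=r\,\frac d{dr}\Big(r\operatorname{tr}(\Omega J(r\tau))-H(r\tau)\Big).
\end{aligned}$$
The function $F(w)=\int_0^sH(r\tau(w))\,dr/r$ is smooth and bounded, because $H(0)=0$, the derivatives of $H$ are bounded, and $\tau$ is bounded. Integrating the last inequality against $dr/r$ gives
$$LF\ge s\operatorname{tr}(\Omega J(s\tau))-H(s\tau).$$
Lemma 6(a) and (12) now give $s\,a(s)\le E$.

### Step 2. For $0<s\le1$ we have $b(s)\le 192E/((p-1)s)$.

Apply Lemma 6(b) to $Z=J(s\tau)y$. Its divergence, which is integrable by Lemma 6(c), is
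$$\operatorname{tr}(\tau J)+s\sum_k\big(dJ[\partial_k\tau]\,y\big)_k .$$
For any symmetric matrix $X$,
$$\sum_k\big(X(\partial_k\tau)Xy\big)_k=X_{ki}\psi_{ijk}(Xy)_j=\sum_\alpha\operatorname{tr}(B_\alpha X)\,(\tau^{1/2}Xy)_\alpha .$$
Thus Lemma 4(a), (12), (13) and Cauchy–Schwarz give
$$b(s)\le\frac Es+s\sqrt{\gamma(s)}\sqrt{-b'(s)},\qquad\text{where}\quad\gamma(s)=\sum_{i,\alpha}\iint(\operatorname{tr}B_\alpha X_i)^2\,dx\,d\nu.\tag{14}$$

We next estimate $\gamma$. Since $X_2$ has rank at most one, $(\operatorname{tr}B_\alpha X_2)^2=\operatorname{tr}(B_\alpha X_2B_\alpha X_2)$. By (5) and (13), the terms with $i=2$ therefore contribute at most $-a'(s)$.

For $i=1$, write $X_1=U^{p/2-1}\nabla^2U-(2-p)\kappa^{-1/2}X_2$ and use (6). Together with Step 1, this gives
$$\gamma(s)\le\frac4s\,a(s/2)+\Big(1+\frac{2(2-p)^2}\kappa\Big)(-a'(s))\le\frac{8E}{s^2}+\frac4{p-1}(-a'(s)).$$
Using Step 1 again,
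$$\int_{s/2}^sr^2\gamma(r)\,dr\le4Es+\frac{4s^2}{p-1}\,a(s/2)\le\frac{12Es}{p-1}.\tag{15}$$

If $b(s)\le4E/s$, the claim holds. Otherwise, for $r\in[s/2,s]$ we have $E/r\le 2E/s<b(s)/2\le b(r)/2$. Then (14) gives
$$\frac12\le\big(r^2\gamma(r)\big)^{1/2}\Big(\frac{-b'(r)}{b(r)^2}\Big)^{1/2}.$$
Integrate over $[s/2,s]$. By Cauchy–Schwarz, (15), and $\int_{s/2}^s(-b'/b^2)\,dr\le1/b(s)$, we obtain
$$\frac{s^2}{16}\le\frac{12Es}{(p-1)\,b(s)} .$$
This proves the claim.

### Step 3. The inequalities on the torus.

For $0\le s\le1$ and $1\le t\le2$ put
$$u(s,t,x)=\int U_{s\tau(w)}\big(x+ty(w)\big)\,d\nu(w).$$
This function is continuous and positive, and $u(0,t,\cdot)=A_tf$. In the next two displays, the spatial derivatives of $U=U_{s\tau(w)}$ are evaluated at $x+ty(w)$. We have
$$\partial_tu=\int y\cdot\nabla U\,d\nu,\qquad\partial_su=\frac12\int\operatorname{tr}(\tau\nabla^2U)\,d\nu .$$
Apply Lemma 6(b) to the vector field $w\mapsto(\nabla U_{s\tau(w)})(x+ty(w))$. It yields
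$$\partial_tu=2t\,\partial_su+\frac s2D,\qquad D=\int\psi_{ijk}\,\partial_{ijk}U\,d\nu.\tag{16}$$

Now use Jensen's inequality for $Q$ with respect to $\nu$, and translate the $x$ variable separately for each $w$. This gives
$$\int u^{p-2}(\partial_tu)^2\,dx\le b(s).$$
The same argument, followed by (7) and Step 1, gives
$$\int u^{p-2}D^2\,dx\le\frac8{s^2}\,a(s/2)\le\frac{16E}{s^3}.$$
By (16) and Step 2,
$$\|\partial_t(u^{p/2})\|_2+\|\partial_s(u^{p/2})\|_2\le C\Big(\frac{E}{(p-1)s}\Big)^{1/2}.$$

Let $0<h\le1$. Integrate along the three segments
$$(s,t)=(0,1)\to(h,1)\to(h,1+h)\to(0,1+h).$$
We obtain
$$\|(A_{1+h}f)^{p/2}-(A_1f)^{p/2}\|_2^2\le\frac{CEh}{p-1}.$$
Since $E=\frac4{p(p-1)}(\|f\|_p^p-\|P_1f\|_p^p)$, this is (1) on the torus.

For (2), note that $P_1f=U_I$. Jensen's inequality and Lemma 4(c) give
$$\|\partial_t(A_tU_I)^{p/2}\|_2^2\le\int y\cdot J(I)y\,d\mu(y)=\operatorname{tr}J(I)\le H(I).$$
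Integrating over $0\le t\le1$ gives (2) on the torus.

### Step 4. Removing the extra assumptions.

Let $0\le f\in C_c^\infty(\mathbb R^n)$ and put $f_N=\sum_{z\in\mathbb Z^n}f(\cdot+Nz)$. The torus inequalities hold for $f_N+\varepsilon$, and hence for $f_N$.

For large $N$, the integral of $f_N^p$ over $[-N/2,N/2]^n$ equals $\|f\|_p^p$. The integral of $(P_1f_N)^p$ over this cube is at least $\|P_1f\|_p^p$, because $(\sum a_z)^p\ge\sum a_z^p$ for $a_z\ge0$. Also, $f_N\to f$ pointwise and boundedly. Fatou's lemma gives (1) and (2) on $\mathbb R^n$ for regular $\mu$.

Given any isotropic log-concave $\mu$, convolve it with a Gaussian of covariance $\varepsilon I$, condition on the ball of radius $1/\varepsilon$, and make the result isotropic by an affine map. The first two moments converge, so these affine maps can be chosen to tend to the identity. We obtain regular isotropic log-concave measures converging weakly to $\mu$. The corresponding averages of $f$ and of $P_1f$ converge pointwise, and Fatou's lemma applies again.

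Finally, $|a^{p/2}-b^{p/2}|^2\le|a-b|^p$ for $a,b\ge0$. So both inequalities extend by density to all nonnegative $f\in L^p$. ∎

## 5. Square function estimates

For $l\in\mathbb Z$ and $k\ge0$ put $t_{l,k,j}=2^l(1+j2^{-k})$. Define
$$T_{l,0,0}=A_{2^l}-P_{2^l},\qquad T_{l,k,j}=A_{t_{l,k,j+1}}-A_{t_{l,k,j}}\quad(k\ge1,\ 0\le j<2^k).$$

**Proposition 7.** *Let $1<p\le2$, $k\ge0$ and $S\subset\{0,\dots,2^k-1\}$. Put $\delta=2^{-k}|S|$. Then*
$$\Big\|\Big(\sum_{l\in\mathbb Z}\sum_{j\in S}|T_{l,k,j}f|^2\Big)^{1/2}\Big\|_p\le\frac{C\sqrt\delta}{(p-1)^6}\,2^{-(p-1)k/16}\,\|f\|_p .$$

We first prove a bound with polynomial loss, and then interpolate it with an $L^2$ bound.

**Lemma 8.** *With the same notation, for $1<q<2$ and every integer $m\ge0$,*
$$\Big\|\Big(\sum_l\sum_{j\in S}|T_{l,k,j}P_{2^{l-m}}f|^2\Big)^{1/2}\Big\|_q\le\frac{C\sqrt\delta}{(q-1)^2}\,(k+m+1)^3\,\|f\|_q .$$

*Proof.* We may assume $f\ge0$ and $\|f\|_q=1$. Put
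$$\beta=\frac1{q-1},\qquad f_l=P_{2^{l-m}}f,\qquad v_l(t)=(A_tf_l)^{q/2}.$$
The function $e(r)=\|P_rf\|_q^q$ is nonincreasing, with values in $[0,1]$. So the numbers $d_l=e(2^{l-m-1})-e(2^{l+2})$ are nonnegative, and telescoping gives $\sum_ld_l\le m+3$.

Let $0<t\le2^{l+1}$ and $t\le t'\le2t$. Then $P_tf_l=P_rf$ for some $r\le2^{l+2}$, so (1) gives
$$\|v_l(t')-v_l(t)\|_2^2\le C\beta^2\,\frac{t'-t}t\,d_l.\tag{17}$$

With $t_0=2^{l-m-1}$ we have $f_l=P_{t_0}P_{\sqrt3t_0}f$. Applying (2) to $P_{\sqrt3t_0}f$ gives $\|v_l(t_0)-v_l(0)\|_2^2\le2\beta d_l$. We pass from $t_0$ to $2^l$ by $m+1$ doublings, using (17) at each one. Summing over $l$ yields
$$\sum_l\|v_l(2^l)-v_l(0)\|_2^2\le C\beta^2(m+1)^3.\tag{18}$$
Inequality (17) also gives, for $i\ge0$ and $0\le j<2^i$,
$$\sum_l\|v_l(t_{l,i,j+1})-v_l(t_{l,i,j})\|_2^2\le C\beta^2(m+1)2^{-i}.\tag{19}$$

Let $v^*$ be the pointwise supremum of all the functions $v_l(0)$ and $v_l(t_{l,k,j})$, for $l\in\mathbb Z$ and $0\le j\le2^k$. By binary expansion, each $t_{l,k,j}$ is reached from $2^l$ using at most one grid step at each level $i=0,\dots,k$. Therefore
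$$v^*\le\sup_lv_l(0)+\Big(\sum_l|v_l(2^l)-v_l(0)|^2\Big)^{1/2}+\sum_{i=0}^k\Big(\sum_l\sum_{j<2^i}|v_l(t_{l,i,j+1})-v_l(t_{l,i,j})|^2\Big)^{1/2}.$$
By (3), (18) and (19),
$$\|v^*\|_2\le C\beta(k+m+1)^{3/2}.\tag{20}$$

If $t,t'$ belong to $\{0\}\cup\{t_{l,k,j}:0\le j\le 2^k\}$, the mean value theorem gives
$$|A_{t'}f_l-A_tf_l|\le2\,(v^*)^{2/q-1}\,|v_l(t')-v_l(t)| .$$
Hölder's inequality gives $\|(v^*)^{2/q-1}g\|_q\le\|v^*\|_2^{2/q-1}\|g\|_2$ for every $g$, and $0<2/q-1<1$. For $k\ge1$, the lemma now follows from (20) and from (19) with $i=k$, summed over $j\in S$.

For $k=0$, the same argument with (18) in place of (19) gives
$$\Big\|\Big(\sum_l|A_{2^l}f_l-f_l|^2\Big)^{1/2}\Big\|_q\le C\beta^2(m+1)^3.$$
This also holds with $P$ in place of $A$, because the standard Gaussian measure is isotropic and log-concave. The triangle inequality finishes the proof. ∎

*Proof of Proposition 7.* The multiplier $\hat\mu(\xi)=\int e^{i\xi\cdot y}d\mu(y)$ satisfies Bourgain's estimates [B1]:
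$$|\hat\mu(\xi)-1|\le|\xi|,\qquad|\hat\mu(\xi)|\le C/|\xi|,\qquad|\xi\cdot\nabla\hat\mu(\xi)|\le C\min(1,|\xi|).\tag{21}$$

We recall the proof, to show that symmetry is not needed. The bounds by $|\xi|$ follow from isotropy. Let $g$ be the density of the marginal of $\mu$ in the direction of $\xi$. It is log-concave with mean $0$ and variance $1$. Hence it is unimodal and satisfies the standard bound $g(r)\le Ce^{-c|r|}$. If $r_0$ is a mode, then $g$ and $rg(r)$ have total variation at most $2g(r_0)$ and $2+2|r_0|g(r_0)$, respectively. One integration by parts gives each of the remaining bounds.

Put $\omega(r)=\min(r,1/r)$ and $\rho=2^l|\xi|$. By (21), the multiplier of $T_{l,k,j}$ satisfies
$$|\widehat T_{l,k,j}(\xi)|\le C\min(2^{-k}\rho,\ 2^{-k},\ \rho^{-1})\le C2^{-3k/4}\omega(\rho)^{1/4}.$$
We also have $|\widehat\Delta_{l+i}(\xi)|\le C\omega(2^i\rho)$ and $\omega(\rho)\omega(2^i\rho)\le2^{-|i|}$. Summing geometric series gives, uniformly in $\xi$,
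$$\sum_l|\widehat T_{l,k,j}|\le C2^{-3k/4},\qquad\sum_l|\widehat T_{l,k,j}\,\widehat\Delta_{l+i}|\le C2^{-3k/4-|i|/4}.\tag{22}$$

Let $R_{l,0}=P_{2^l}$, and let $R_{l,m}=\Delta_{l-m}$ for $m\ge1$. Then $\sum_{m\ge0}R_{l,m}$ converges strongly to the identity on $L^p$. Consider the linear $\ell^2$-valued operator
$$f\longmapsto\big(T_{l,k,j}R_{l,m}f\big)_{l\in\mathbb Z,\ j\in S}.$$
By Plancherel's theorem and (22), its $L^2$ norm is at most $C\sqrt\delta\,2^{-(k+m)/4}$. By Lemma 8 with $q=(1+p)/2$, its $L^q$ norm is at most $C\sqrt\delta\,(p-1)^{-2}(k+m+1)^3$.

If $1/p=(1-\theta)/q+\theta/2$, then $\theta=\frac{p-1}{p(2-q)}\ge\frac{p-1}2$. By interpolation, the $L^p$ norm of this operator is at most
$$\frac{C\sqrt\delta}{(p-1)^2}(k+m+1)^3\,2^{-(p-1)(k+m)/8}\le\frac{C\sqrt\delta}{(p-1)^5}\,2^{-(p-1)(k+m)/16}.$$
Summing over $m\ge0$ proves the proposition. ∎

## 6. Proofs of Theorems 1 and 2

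Let $f\in L^p$ with $1<p<\infty$, and let $p'=p/(p-1)$. The density of $\mu$ belongs to $L^{p'}$, so $t\mapsto A_tf(x)$ is continuous on $(0,\infty)$ for every $x$. Put
$$\mathcal G_kf=\Big(\sum_{l\in\mathbb Z}\ \sum_{0\le j<2^k}|T_{l,k,j}f|^2\Big)^{1/2}.$$

For $t\in[2^l,2^{l+1})$, let $[t]_k$ be the largest point $t_{l,k,j}$ not exceeding $t$. In particular $[t]_0=2^l$. Define
$$\phi_0(t)=T_{l,0,0}f,\qquad\phi_k(t)=A_{[t]_k}f-A_{[t]_{k-1}}f\quad(k\ge1).$$
By continuity, $A_tf-P_{[t]_0}f=\sum_{k\ge0}\phi_k(t)$.

The function $\phi_k$ is constant on each interval $[t_{l,k,j},t_{l,k,j+1})$. For $k\ge1$, its value there is $0$ if $j$ is even, and $T_{l,k,j-1}f$ if $j$ is odd. Hence, for all $k\ge0$, we have $\sup_t|\phi_k(t)|\le\mathcal G_kf$ and $V_2(\phi_k)\le2\mathcal G_kf$. Consequently
$$\sup_t|A_tf-P_{[t]_0}f|+V_2\big(A_tf-P_{[t]_0}f\big)\le3\sum_{k\ge0}\mathcal G_kf.\tag{23}$$

**Proof of Theorem 1.** For $1<p\le2$, Proposition 7 with $\delta=1$ gives
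$$\sum_k\|\mathcal G_kf\|_p\le C(p-1)^{-7}\|f\|_p .$$
Combine this with (23) and the maximal inequality in (3). For $p>2$, use the pointwise inequality $|A_tf|^{p/2}\le A_t(|f|^{p/2})$ and the case $p=2$. ∎

**Proof of Theorem 2.** We claim that for every $1<p<\infty$,
$$\|\mathcal G_kf\|_p\le C_p2^{-c_pk}\|f\|_p.\tag{24}$$
For $p\le2$ this is Proposition 7.

Let $p>2$ and $q=(1+p')/2$. Fix $k$ and $j$, and let $(\varepsilon_l)$ be a finitely supported sequence with $|\varepsilon_l|\le1$. Put
$$W_i=\sum_l\varepsilon_l\,\Delta_{l+i}\,T_{l,k,j}.$$
By Proposition 7 with $S=\{j\}$, and by (3),
$$|\langle W_if,g\rangle|\le\Big\|\Big(\sum_l|T_{l,k,j}f|^2\Big)^{1/2}\Big\|_q\Big\|\Big(\sum_l|\Delta_lg|^2\Big)^{1/2}\Big\|_{q'}\le C_p2^{-k/2}\|f\|_q\|g\|_{q'} .$$
By (22), $\|W_i\|_{2\to2}\le C2^{-3k/4-|i|/4}$. Interpolating and summing over $i\in\mathbb Z$ gives
$$\Big\|\sum_l\varepsilon_lT_{l,k,j}\Big\|_{p'\to p'}\le C_p2^{-k/2-c_pk}.$$

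A Fourier multiplier has the same norm on $L^p$ as on $L^{p'}$. Khintchine's inequality and monotone convergence therefore give
$$\Big\|\Big(\sum_l|T_{l,k,j}f|^2\Big)^{1/2}\Big\|_p\le C_p2^{-k/2-c_pk}\|f\|_p .$$
Square this and sum over the $2^k$ values of $j$, using the triangle inequality in $L^{p/2}$. This proves (24).

By (23) and (24), $\|V_2(A_tf-P_{[t]_0}f)\|_p\le C_p\|f\|_p$. Taking $\mu$ Gaussian gives the same bound for $P_tf-P_{[t]_0}f$. Subtracting proves the first assertion of the theorem.

The other two assertions follow from (4) and the elementary inequalities
$$V_r(\phi+\tilde\phi)\le V_r(\phi)+V_2(\tilde\phi),\qquad\lambda N_\lambda(\phi+\tilde\phi)^{1/2}\le\lambda N_{\lambda/2}(\phi)^{1/2}+2V_2(\tilde\phi),$$
applied with $\phi=P_tf$ and $\tilde\phi=A_tf-P_tf$. ∎
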